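\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cdn}[thm]{Condition}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\F{\mathbb F}\def\Af{\mathbb A_f}\def\bG{\mathbf G}\def\bx{\mathbf x}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cH{\mathcal H}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\Gal{\operatorname{Gal}}\def\End{\operatorname{End}}\def\ord{\operatorname{ord}}
\def\MT{\mathrm{MT}}\def\SL{\mathrm{SL}}\def\Sp{\mathrm{Sp}}\def\SF{\mathrm{SF}}
\def\Sh{\mathrm{Sh}}\def\ad{\mathrm{ad}}\def\der{\mathrm{der}}\def\scn{\mathrm{sc}}
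\def\trdeg{\operatorname{trdeg}}

\title{Categoricity of Shimura varieties\\ and the Mumford--Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

The covering map of a complex variety is an analytic object, but it obeys many algebraic rules, and one can ask whether these rules determine it. This is a question of categoricity. Zilber \cite{Zi1} treated the exponential function, and Harris \cite{Ha} the modular $j$-function. Harris takes the first-order theory of the two-sorted structure $j:\mathbb H\to\C$, and adds that the fibres of $j$ are $\SL_2(\Z)$-orbits and that the field has infinite transcendence degree. He proves that the result has one model in each infinite cardinality. The arithmetic input is Serre's open image theorem.

Daw and Harris \cite{DH} extended this to modular and Shimura curves, and Baldwin and Nagloo \cite{BN} studied non-arithmetic Fuchsian groups. In higher dimension, Eterovi\'c \cite{Et} added predicates for special domains and characterised categoricity by open image conditions. He verified these for the moduli spaces $\cA_2$ and $\cA_3$ of principally polarised abelian varieties. Zilber \cite{Zi2} has a general $\aleph_1$-categoricity theorem for different classes, built from o-minimal structures.

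At $\cA_4$ one meets an old problem. Let $A$ be an abelian variety over a number field. Let $M$ be its Mumford--Tate group, and $H_\ell$ the identity component of the Zariski closure of its $\ell$-adic Galois image. The \emph{Mumford--Tate conjecture} says that $H_\ell=M_{\Q_\ell}$. Many cases are known \cite{Pi,Va,Lo}. However, if $\dim A=4$ and $M=\mathrm{GSp}_8$, these results allow $H_\ell$ to have type $A_1^3$, like the group in Mumford's example \cite{Mu}; see \cite{No} and \cite[5.4]{CM}. A proof for fourfolds was announced by Zhao (see \cite{CF}), but I know of no published one. We settle this case, among others.

\begin{main}\label{A}
The Mumford--Tate conjecture holds for an abelian variety $A$ over a number field in each of the following cases:
\begin{enumerate}
\item[(i)] for all sufficiently large $\ell$, every simple factor of $H_\ell$ over $\bar\Q_\ell$ has type $A_1$;
\item[(ii)] $\dim A\le 8$.
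\end{enumerate}
\end{main}

Nothing is assumed about $M$ in (i). Our second theorem shows that the conjecture is the only obstruction to categoricity. We use Eterovi\'c's language together with symbols for the maps to the congruence covers, in the spirit of \cite[Chapter 3]{Ha}. Precise definitions are in \S\ref{prelim}. Write $T$ for the complete first-order theory and $\SF$ for the standard fibres axiom. The \emph{algebraic part} of a model is the substructure lying over $\bar\Q$.

\begin{main}\label{B}
Fix a Shimura datum of Hodge type.
\begin{enumerate}
\item[(i)] Two models of $T\wedge\SF$ are isomorphic if and only if they have the same transcendence degree and isomorphic algebraic parts.
\item[(ii)] Suppose that the Mumford--Tate conjecture holds at every $\bar\Q$-point of the Shimura variety. Then $T\wedge\SF\wedge\trdeg(F)\ge\aleph_0$ has exactly one model in each infinite cardinality. Otherwise it has exactly $2^{\aleph_0}$ models in each infinite cardinality.
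\end{enumerate}
\end{main}

Together these give an unconditional result.

\begin{main}\label{C}
For every $g\le 8$, the theory $T\wedge\SF\wedge\trdeg(F)\ge\aleph_0$ of $\cA_g$ has exactly one model in each infinite cardinality.
\end{main}

By Theorem \ref{B}, the same statement for all $g$ is equivalent to the full Mumford--Tate conjecture for abelian varieties. We do not prove that.

Here is the idea behind Theorem \ref{A}. If the conjecture fails, the Galois orbits of level structures on $A$ are much smaller than their monodromy orbits. This yields a polynomial of very small degree vanishing at very many points isogenous to $A$. The rational points of one Frobenius torus give $p$-adic congruences among such points, and these force the vanishing to spread to infinitely many of them. That contradicts the Andr\'e--Pink--Zannier theorem.

Several ingredients have precedents. Extrapolation by congruences coming from Frobenius goes back to Dobrowolski \cite{Do}. A large supply of covers is played against an arithmetic bound in \cite{CDT}. Our sets of isogeny degrees are modelled on G\'al's sets with large gcd sums \cite{Ga}. The link between the conjecture and Galois orbits in Hecke orbits is developed in \cite{UY,RY}. The shape of Theorem \ref{B}(i), and its proof by independent systems, follow \cite{BHP,Et}.

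\subsection{Outline}

Section \ref{mod} sets up the structures, axiomatises them, and proves Theorem \ref{B}. Section \ref{gal} proves Theorem \ref{A}. It uses no model theory and can be read first. Section \ref{ext} explains where the method stops.

\section{The cover of a Shimura variety}\label{mod}

\subsection{Preliminaries}\label{prelim}

Fix a Shimura datum of Hodge type with a symplectic embedding. Let $\bG$ be its adjoint group, $X$ a connected component of its domain, and $G=\bG(\Q)^+$. A point $u\in X$ gives an abelian variety $A_u$ up to isogeny. For a tuple $u$, let $A_u$ be the product.

A lattice in $\operatorname{Lie}\bG$ defines principal congruence subgroups $K(N)\subset\bG(\Af)$. Put $\Gamma_N=G\cap K(N)$, and let $j_N:X\to S_N=\Gamma_N\backslash X$ be the quotient map. We regard $S_N$ as a component of the canonical model $\Sh_{K(N)}$, embedded in projective space over the reflex field. Let $k_0\subset\bar\Q$ be generated over the reflex field by the special points of all the $S_N$.

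For $u\in X^n$ with Mumford--Tate group $\MT(u)\subset\bG^n$, the set $D=\MT(u)(\R)^+u$ is called a \emph{special domain}. We write $M_D=\MT(u)^{\der}$. There are countably many special domains.

Our language has a covering sort $U$, with a function for each $g\in G$ and a predicate for each special domain. It has a field sort $F$ with constants for $k_0$, and maps $j_N:U\to S_N(F)$. The \emph{standard model} has $U=X$ and $F=\C$. The axiom $\SF$ says that each fibre of each $j_N$ is a single $\Gamma_N$-orbit. For the modular curve this is essentially the structure of \cite[Chapter 2]{Ha}. For a tuple $u$ we put $\hat u=(j_N(u))_N$, and we write $\hat U=\{\hat u:u\in U\}$.

\subsection{Algebro-geometric background}

We use the following standard facts; see \cite{De1,De2,Mo}.
\begin{itemize}
\item[(S1)] Special domains are stable under products, non-empty intersections, permutations and projections of coordinates, and translation by $G^n$. They are real algebraic subsets of $X^n$, and a proper special subdomain has smaller dimension.
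\item[(S2)] $Z_{D,N}=j_N(D)$ is a closed irreducible subvariety of $S_N^n$. It is defined over $k_0$, since its special points are dense.
\item[(S3)] Put $\Gamma_{D,N}=M_D(\Q)\cap\Gamma_N^n$; this group preserves $D$. For $N$ sufficiently divisible, $\Gamma_N$ acts freely and $\Gamma_{D,N}\backslash D\to S_N^n$ is a closed immersion \cite[1.15]{De1}. Hence any $\gamma\in\Gamma_N^n$ with $\gamma D\cap D\neq\emptyset$ lies in $\Gamma_{D,N}$.
\end{itemize}
For such $N$, the cover $\hat Z_D=\varprojlim Z_{D,N'}$ of $Z_{D,N}$ is Galois. Its group $\Pi_{D,N}$ is the closure of $\Gamma_{D,N}$ in $M_D(\Af)$, and it acts over $k_0$.

Let $M$ be a semisimple $\Q$-group with simply connected cover $M^{\scn}$. Call a compact adelic group \emph{large in $M$} if it contains the image of a compact open subgroup of $M^{\scn}(\Af)$. By strong approximation, $\Pi_{D,N}$ is commensurable with such an image for $M_D$.

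\begin{lem}\label{large}
Let $\Pi,\Pi'$ be large in $M$, and let $b\geq1$. Then the following are large in $M$: the open subgroups of $\Pi$, the closed group generated by the $b$-th powers in $\Pi$, and the closure of $[\Pi,\Pi']$.
\end{lem}
\begin{proof}
Both groups contain the image of a compact open subgroup $\prod C_\ell$. For almost all $\ell$, the group $C_\ell$ is topologically perfect and generated by its pro-$\ell$ subgroups. For the other $\ell$, its $b$-th powers generate an open subgroup, and so do its commutators, because its Lie algebra is semisimple.
\end{proof}

The almost simple $\Q$-factors $M_i$ of $M_D$ give a decomposition $D=\prod D_i$. Fix a special point in each $D_i$. For $u\in D$, let $u^{(i)}\in D$ have the same $D_i$-coordinate as $u$ and the fixed special coordinates elsewhere. The graph of $u\mapsto u^{(i)}$ is a special domain.

Say that $D$ \emph{extends} $D'$ if a coordinate projection maps $D$ onto $D'$. Then $M_D$ is an almost direct product $M'M''$, where $M'\to M_{D'}$ is an isogeny and $M''$ maps trivially. Correspondingly $D=D'\times D''$. For special $s\in D''$, the set $D'\times\{s\}$ is a special domain with group $M'$. The next definition removes the isogeny.

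\begin{dfn}
$D'$ is \emph{full} if, for every extension $D$, each almost simple factor of $M_{D'}$ lifts isomorphically to a direct factor of $M_D$. In that case $M_D=M_{D'}\times M''$.
\end{dfn}

\begin{lem}\label{full}
\begin{enumerate}
\item[(a)] Every special domain has a full extension which projects bijectively onto it.
\item[(b)] If the projections of $D\subset X^n\times X^m$ to $X^n$ and $X^m$ are full, then $D$ is full.
\item[(c)] Let $D$ extend a full domain $D'$. Every $N$ has a multiple $N'$ with the following property. If $u\in D'$ and $z\in Z_{D,N'}$ lies over $j_{N'}(u)$, then there is $w\in D$ over $u$ such that $j_N(w)$ is the image of $z$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Two extensions have a common extension, their fibre product. Each factor has only finitely many central covers. So there is an extension $D$ in which the lifts $M_i$ of the original factors are all as large as possible. Replacing $D''$ by a special point makes the projection bijective. Now adjoin the coordinates of all the $u^{(i)}$. In any further extension, projection to $u^{(i)}$ maps the lift of $M_i$ isomorphically onto $M_i$ and kills the other factors. So that lift is a direct factor.

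(b) Every factor of $M_D$ lifts a factor of one of the two projections, and every extension of $D$ extends both projections.

(c) Choose $N'$ as in (S3) for $D'$, and so divisible that $\Gamma_{D',N'}\times\{1\}\subset\Gamma_{D,N}$. Write $z=j_{N'}(w_1)$ with $w_1\in D$. Some $\gamma\in\Gamma_{D',N'}$ sends the projection of $w_1$ to $u$. Take $w=(\gamma,1)w_1$.
\end{proof}

\subsection{Axiomatisation and completeness}

Let $T$ consist of the following axioms. Proposition \ref{complete} shows that this agrees with the notation of the introduction.
\begin{itemize}
\item[(T1)] $F$ is an algebraically closed extension of $k_0$.
\item[(T2)] The predicates are non-empty and satisfy the same identities for products, intersections (possibly empty), permutations and projections as in the standard model. The predicate $X$ names $U$, and the graph of each $g\in G$ is named by the corresponding special domain.
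\item[(T3)] The $j_N$ are compatible with the transition maps, and $j_N(D)=Z_{D,N}(F)$.
\item[(T4)] The statements of Lemma \ref{full}(c), with a fixed choice of $N'$ in each case.
\end{itemize}
In a model of $T$, every tuple $u$ lies in a smallest special domain $D(u)$, and $D(u,w)$ extends $D(u)$. We call $u$ full if $D(u)$ is full.

The axioms are $\forall\exists$, so directed unions of models of $T\wedge\SF$ are models. The part of a model over an algebraically closed subfield is also a model. To check the projections in (T2), lift through $D'\times\{s\}$, whose image in $S_N^n$ is finite over that of $D'$.

\begin{lem}\label{rigid}
In a model of $T\wedge\SF$:
\begin{enumerate}
\item[(a)] $j_N(u)$ lies on no proper special subvariety of $Z_{D(u),N}$;
\item[(b)] $u\in D$ if and only if $\hat u\in\hat Z_D$.
\end{enumerate}
Hence an isomorphism of models is the same as a $k_0$-isomorphism of fields carrying $\hat U$ onto $\hat U'$.
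\end{lem}
\begin{proof}
If $j_N(u)\in Z_{D,N}$, then (T3) and $\SF$ give $\gamma_N\in\Gamma_N^n$ with $\gamma_Nu\in D$. Thus $\dim D\ge\dim D(u)$, which proves (a).

Suppose this holds for all $N$, and fix $N_0$ as in (S3). For $N_0\mid N$ we get $\gamma_N\gamma_{N_0}^{-1}\in\Gamma_{D,N_0}$. In the limit $\gamma_{N_0}\in M_D(\Af)$. So $\gamma_{N_0}\in\Gamma_{D,N_0}$ and $u\in D$. This proves (b). The last statement follows, since the diagonal and the graphs of elements of $G$ are special domains.
\end{proof}

\begin{pro}\label{complete}
$T$ is complete.
\end{pro}
\begin{proof}
Take two $\aleph_1$-saturated models. Consider triples $(u,u',\sigma)$, where $u,u'$ are full tuples with $D(u)=D(u')$, and $\sigma$ is a $k_0$-isomorphism of countable subfields with $\sigma\hat u=\hat u'$. These preserve unnested atomic formulas, so it suffices to show that they form a back-and-forth system. Field elements can be added by saturation.

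By Lemma \ref{full}(a) it remains to treat a full tuple $w$ extending $u$. Put $D=D(w)$ and extend $\sigma$ to $\hat w$. We need $w'\in D$ over $u'$, with $\hat w'=\sigma\hat w$, lying in no proper special subdomain of $D$. By saturation we may consider one level $N$ and finitely many proper subdomains $E_1,\dots,E_r$.

Axiom (T4) gives $w'\in D$ over $u'$ with the right image at level $N$. Every translate of $w'$ by $\Gamma''=M''(\Q)\cap\Gamma_{D,N}$ also has these properties. If all these translates lay in $\bigcup E_i$, then $\Gamma''D(w')\subset\bigcup E_i$ in the standard model. But $\Gamma''$ is Zariski dense in $M''$, and $D(w')$ projects onto $D(u')$. So $D=M''(\R)^+D(w')\subset\bigcup E_i$, which is absurd.
\end{proof}

\subsection{The action of Galois on the pro-\'etale cover}

Let $u$ be a tuple in a model of $T\wedge\SF$, let $D=D(u)$, and take $N$ as in (S3). For a field $k\supset k_0(j_N(u))$, the action on the fibre of $\hat Z_D$ through $\hat u$ gives
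\[\rho_u:\Gal(\bar k/k)\to\Pi_{D,N}.\]
Largeness of the image does not depend on $N$, and is unaffected by finitely generated extensions of $k$.

\begin{cdn}\label{O}
For every $n$ and every $u\in X^n$ with $j_1(u)$ algebraic, the image of $\rho_u$ over $k_0(j_N(u))$ is large in $M_{D(u)}$.
\end{cdn}

By Lemma \ref{rigid}(a), this implies the same statement for the algebraic part of any model.

\begin{pro}\label{OMT}
Condition \ref{O} holds if and only if the Mumford--Tate conjecture holds for $A_u$ whenever $u\in X$ and $j_1(u)$ is algebraic.
\end{pro}
\begin{proof}
Take a tuple $u$ with $j_1(u)$ algebraic, and a sufficiently large number field $K$. By functoriality of canonical models, $\rho_u$ over $k_0K$ is the adelic Tate module representation of $A_u$, followed by the surjection $\MT(A_u)\to\MT(u)$ (see \cite{UY}). This surjection has central kernel. So largeness gives $H_\ell\supset\MT(A_u)^{\der}$. The connected centres always agree \cite[1.3.1]{Va}, and the conjecture follows.

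Conversely, the conjecture is stable under products \cite{Co}, so it holds for $A_u$. Then each $\ell$-adic image is open, and for almost all $\ell$ it contains the commutator subgroup of $\MT(A_u)(\Z_\ell)$ \cite[Theorem A]{CM}. After enlarging $K$, the adelic image is the product of the $\ell$-adic images \cite{Se}. It is therefore large over $K$.

By the reciprocity law, every special point is defined over an abelian extension of a number field of bounded degree. So for some $b$, all commutators of $b$-th powers in $\Gal(\bar\Q/K)$ fix $k_0$. Now apply Lemma \ref{large}.
\end{proof}

The geometric counterpart needs no hypothesis; compare \cite{Ba}.

\begin{pro}\label{geom}
Let $u$ be a tuple in a countable model of $T\wedge\SF$, and let $F_1\subset F$ be algebraically closed. There is a set $I$ of factors of $M_{D(u)}$ such that the image of $\rho_u$ over $F_1(j_N(u))$ is large in $\prod_{i\in I}M_i$, and $u^{(i)}$ lies over $F_1$ for $i\notin I$.
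\end{pro}
\begin{proof}
Embed $F$ in $\C$ over $k_0$. The locus $Y$ of $j_N(u)$ over $F_1$ is geometrically irreducible, and Hodge generic in $Z_{D(u),N}$ by Lemma \ref{rigid}(a). By the normality theorem \cite[Theorem 1]{An}, the connected algebraic monodromy group of its smooth part is $\prod_{i\in I}M_i$ for some $I$.

The Galois image contains the closure of the monodromy group. This closure is large in $\prod_{i\in I}M_i$, by strong approximation for finitely generated Zariski dense groups of integral matrices \cite{Nr}. For $i\notin I$ the monodromy in $M_i^{\ad}$ is finite. By the theorem of the fixed part, the $D_i$-coordinate is then locally constant on $Y$. So the algebraic function $j_N(u^{(i)})$ on $Y$ is constant, and its value lies in $F_1$.
\end{proof}

\subsection{Necessary conditions}

\begin{pro}\label{nec}
If Condition \ref{O} fails, there are $2^{\aleph_0}$ models of $T\wedge\SF$ with field $\C$ and pairwise non-isomorphic algebraic parts.
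\end{pro}
\begin{proof}
Suppose that it fails for $u$, and put $\tilde M=M_{D(u)}^{\scn}$. For a tuple $w$ from $X$, lift $\tilde M$ to $M_{D(u,w)}$ and project, obtaining $\iota_w:\tilde M\to M_{D(w)}$. These maps are compatible with passing to subtuples, and $\iota_{gw}=g\iota_wg^{-1}$.

For $\gamma\in\tilde M(\Q)$ put $\theta_\gamma(w)=\iota_w(\gamma)w$. This map preserves every special domain and has inverse $\theta_{\gamma^{-1}}$. So it is an automorphism of the covering sort.

Given $\kappa\in\tilde M(\Af)$, replace $j_N$ by $j_N^\kappa(w)=[w,\iota_w(\kappa)]\in\Sh_{K(N)}(\C)$. Then
\[j_N^\kappa(w)=[\theta_\gamma^{-1}w,\iota_w(\gamma^{-1}\kappa)],\qquad
j_N^\kappa(\theta_\gamma w)=[w,\iota_w(\kappa\gamma^{-1})].\]
By strong approximation we can take $\gamma$ arbitrarily close to $\kappa$. Given $N$ and finitely many $\Gamma_1$-orbits, we can therefore arrange that on those orbits
\[j_N^\kappa(w)=j_N(\theta_\gamma^{-1}w),\qquad j_N^\kappa(\theta_\gamma w)=j_N(w).\]
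This gives (T3) and $\SF$ for the new structure. For (T4), suppose that $z=j_{N'}(w_1)$ lies over $j_{N'}^\kappa(u_1)$. Choose $\gamma$ for level $N'$ and the orbits of $u_1$ and $w_1$. Lift $\theta_\gamma^{-1}u_1$ in the standard model; the lift lies in the orbit of $w_1$. Then apply $\theta_\gamma$. So each $\kappa$ gives a model, in which $\hat u$ has become $[u,\iota_u(\kappa)]$.

The image of $\rho_u$ is closed and not open in $\Pi_{D(u),N}$. So as $\kappa$ runs through a small compact open subgroup, these points meet $2^{\aleph_0}$ orbits of $\Gal(\bar\Q/k_0)$. One algebraic part meets only countably many orbits, and the set of orbits it meets is an isomorphism invariant.
\end{proof}

\subsection{Sufficient conditions}

\begin{lem}\label{extend}
Let $\cM,\cM'$ be models of $T\wedge\SF$ of finite transcendence degree. Let $F_1,\dots,F_r\subset F$ be algebraically closed, and let $k\subset F$ be finitely generated over $k_0F_1\cdots F_r$. Let $\sigma:k\to F'$ be a $k_0$-embedding with $F/k$ and $F'/\sigma k$ algebraic. Suppose that $\sigma\hat u\in\hat U'$ whenever $u\in U$ lies over some $F_t$. If $r=0$, assume also that $F=\bar\Q$ and that Condition \ref{O} holds. Then $\sigma$ extends to an isomorphism $\cM\to\cM'$.
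\end{lem}
\begin{proof}
By $\SF$ the hypotheses are symmetric in the two models, so we argue back and forth. Suppose that $\sigma$ has been extended to $k(\hat u)$, where $u$ is full and $\sigma\hat u=\hat u'$ for a tuple $u'$ from $U'$. Let $w$ be a full tuple extending $u$. It suffices to extend $\sigma$ so that it sends $\hat w$ to some $\hat w'$. At the end of the construction, any extension to $F$ is an isomorphism by Lemma \ref{rigid}.

Let $I_t$ be the set given by Proposition \ref{geom} for $w$ and $F_t$. For each $t$ and each $i\notin I_t$, adjoin to both $u$ and $w$ a full bijective extension of $w^{(i)}$. These tuples lie over $F_t$, so $\sigma$ already treats them correctly. By Lemma \ref{full}(b), $u$ and $w$ remain full. Put $D=D(w)$. Now $M_D=M_{D(u)}\times M''$, and every factor of $M''$ belongs to every $I_t$.

We claim that the image of $\rho_w$ over $k(\hat u,j_N(w))$ is large in $M''$. Fixing $\hat u$ amounts to intersecting the image with $M''(\Af)$, so for $r=0$ this is Condition \ref{O}.

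For $r\geq1$, choose $k_1\subset k(j_N(w))$, finitely generated over $k_0$, which contains $j_N(w)$, generators of $k$ over $F_1\cdots F_r$, and a transcendence basis of each $F_t$. The groups $\Delta_t=\Gal(F/k_1F_t(\hat u))$ are normal in $\Gal(F/k_1)$, and each has image large in $M''$. Their intersection contains the iterated commutator
\[[\Delta_1,[\Delta_2,\dots,[\Delta_{r-1},\Delta_r]\dots]].\]
So its image is large by Lemma \ref{large}, which proves the claim.

The image is therefore open in $\Pi_{D,N}\cap M''(\Af)$. So for some $N_1$, every point of $\hat Z_D$ over $\hat u$ and $j_{N_1}(w)$ is conjugate to $\hat w$ over $k(\hat u)$. Extend $\sigma$ arbitrarily to $\sigma_1:F\to F'$. By Lemma \ref{rigid}(b) and (T4), there is $w'\in D$ over $u'$ with $j_{N_1}(w')=\sigma_1j_{N_1}(w)$. Then $\sigma_1^{-1}\hat w'=\tau\hat w$ for some $\tau\in\Gal(F/k(\hat u))$, and $\sigma_1\tau$ is the required extension.
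\end{proof}

\subsection{Equivalence results}

\begin{proof}[Proof of Theorem \ref{B}]
(i) Match transcendence bases of the two fields. For a finite subset $s$ of the basis, let $F_s$ be the algebraic closure of $\Q(s)$ and $\cM_s$ the part over $F_s$. Starting from the given isomorphism for $s=\emptyset$, we construct compatible isomorphisms $\cM_s\to\cM'_s$ by induction on $|s|$.

The maps already defined on the $F_t$, for $t\subsetneq s$, glue to their compositum. To see this, take $b\in s$ and a non-empty $C\subset s\setminus\{b\}$. Then $F_{s\setminus\{b\}}$ is linearly disjoint from the compositum of the $F_{s\setminus\{c\}}$, $c\in C$, over the compositum of the $F_{s\setminus\{b,c\}}$. Indeed, any linear relation descends under a place over $F_{s\setminus\{b\}}$ which sends $b$ to a general rational number. So we may glue the maps one at a time. Lemma \ref{extend}, with $r\geq1$, extends the result to $\cM_s$, respecting the bases. The union over all $s$ is an isomorphism. The converse is clear.

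(ii) We first stretch a model $\cM$ containing algebraically independent elements $b_1,b_2,\dots$. Write $[n]=\{b_1,\dots,b_n\}$. The same induction gives isomorphisms $\sigma_s:\cM_{[n]}\to\cM_s$, for $|s|=n$, which are increasing on the $b_i$ and satisfy
\[\sigma_{[n]}=\mathrm{id},\qquad\sigma_s\sigma_t=\sigma_{\sigma_s(t)}\quad(t\subset[n]).\]
These define a functor from finite linear orders to models. Its direct limits are models of every transcendence degree with the same algebraic part as $\cM$.

If the conjecture holds at all algebraic points, then so does Condition \ref{O}, by Proposition \ref{OMT}. Lemma \ref{extend} with $r=0$ then shows that all algebraic parts are isomorphic, and (i) gives uniqueness. Otherwise Propositions \ref{OMT} and \ref{nec} give $2^{\aleph_0}$ algebraic parts, each occurring in every transcendence degree. There are no more than that, since algebraic parts are countable.
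\end{proof}

\section{Images of Galois representations}\label{gal}

Let $A$ be an abelian variety over a number field $K\subset\C$, with groups $M$ and $H_\ell$ as in the introduction. Simple factors of $H_\ell$ are taken over $\bar\Q_\ell$. Most of this section is the proof of the following statement.

\begin{thm}\label{key}
Suppose that $M^{\ad}$ is $\Q$-simple. Suppose also that, for all sufficiently large $\ell$, the simple factors of $H_\ell$ all have type $A$ and at least one has type $A_1$. Then the Mumford--Tate conjecture holds for $A$.
\end{thm}

\subsection{Background}

The following hold after a finite extension of $K$.
\begin{itemize}
\item[(F1)] The $\ell$-adic Galois image lies in $H_\ell$. This group is reductive, lies in $M_{\Q_\ell}$, has the same connected centre, and has commutant $\End(A)\otimes\Q_\ell$. If $H_\ell=M_{\Q_\ell}$ for one $\ell$, then this holds for all $\ell$. (Deligne, Faltings, Larsen--Pink, Vasiu; see \cite[1.1.2--1.1.6, 1.3.1]{Va}.)
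\item[(F2)] Each simple factor of $H_\ell$ is classical, and acts on the Tate module through trivial and minuscule representations \cite[5.11]{Pi}.
\item[(F3)] There is a place $v$ of good reduction, unramified over a prime $p>3$, with the following property. Its Frobenius endomorphism $\pi$ generates a Zariski dense subgroup of a $\Q$-torus $T_v\subset\Q[\pi]^\times$, which is a maximal torus of $H_\ell$ for every $\ell\ne p$. (Serre; see \cite[1.1.5]{Va}.)
\item[(F4)] The adelic Galois image is the product of the $\ell$-adic images \cite{Se}. For large $\ell$, the closure $\cH_\ell$ of $H_\ell$ in $\mathrm{GL}(T_\ell A)$ is reductive over $\Z_\ell$, and the Galois image contains the commutator subgroup of $\cH_\ell(\Z_\ell)$ \cite{Wi,Zy}.
\end{itemize}
We also need two facts about moduli.
\begin{itemize}
\item[(F5)] Suppose that a principally polarised $B'$ has an isogeny of degree $\delta$ to a fixed abelian variety over $\bar\Q$. Then its moduli point, at a fixed level, has logarithmic Weil height $O(1+\log\delta)$. This follows from Faltings's isogeny estimate and comparison of heights \cite[V.4]{FC}.
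\item[(F6)] In a Shimura variety of abelian type, the Zariski closure of a subset of a Hecke orbit is a finite union of weakly special subvarieties \cite{RY}.
\end{itemize}

\subsection{Neighbouring lattices}\label{nbr}

Assume the hypotheses of Theorem \ref{key}. We may suppose that $A$ is principally polarised, and that its endomorphisms and $3$-torsion are defined over $K$. Put $B=A\otimes\Z[i]=A^2$, with the product polarisation and Rosati involution $\dagger$. The purpose of this doubling is to keep all our polarisations principal. The groups $M$ and $H_\ell$ act diagonally on $V=H_1(B(\C),\Q)$ and $V_\ell=V\otimes\Q_\ell$. Write $\Lambda_\ell=T_\ell B$. Extend $v$ to $\bar K$; this identifies the prime-to-$p$ Tate modules of $B$ and of its reduction $\bar B$.

Let $R$ be the tensor product of the centre of $\End(A)\otimes\Q$ with $\Q(i)$. It is a product of CM fields, on which $\dagger$ is complex conjugation. Let $Z$ be the torus $\{z\in R^\times:zz^\dagger\in\mathbb G_m\}$. It contains the connected centre of $H_\ell$. Put $\tilde T=T_vZ\subset R[\pi]^\times$. Let $E$ be a Galois number field splitting $R[\pi]$, and let $d=[E:\Q]$.

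\begin{lem}\label{idem}
There is an idempotent $P\in R[\pi]\otimes E$ with the following property. For every large $\ell$ and every embedding $E\to\Q_\ell$,
\[2P-1=\beta^\vee+\zeta,\]
where $\beta^\vee\in\operatorname{Lie}T_v$ is the coroot of a factor of $H_\ell$ of type $A_1$, and $\zeta\in R\otimes\Q_\ell$ satisfies $\zeta^\dagger=-\zeta$. In particular $P+P^\dagger=1$, and $\lambda(t)=tP+1-P$ is a cocharacter of $\tilde T_E$.
\end{lem}
\begin{proof}
Each homomorphism $\xi:R[\pi]\to E$ gives a character of $T_v$. Group these characters according to $\xi|_R$. Given $E\to\Q_\ell$, each group is the set of weights of an $R$-eigenspace of $V_\ell$, and this eigenspace is isotypic for $H_\ell$ by (F1). By (F2), its weights are the vertices of a product of hypersimplices, one for each simple factor acting non-trivially.

A factor of type $A_1$ contributes a segment, whose edge vector is a root. Every edge of a hypersimplex of dimension at least two lies on a triangular face. So the roots of the factors of type $A_1$ are exactly the vectors of the edges lying on no triangular face. This description does not involve $\ell$. Fix one such vector $\beta$.

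Define $P(\xi)=1$ if $\xi-\beta$ is in the same group as $\xi$, and $P(\xi)=0$ if $\xi+\beta$ is. On the remaining groups the factor with root $\beta$ acts trivially. There define $P(\xi)=1$ or $0$ according as $\xi(i)=\sqrt{-1}$ or $-\sqrt{-1}$. Then $2P-1$ equals $\beta^\vee$ on the eigenspaces of the first kind, and $i/\sqrt{-1}$ on the others. Duality preserves the two kinds, so $\zeta^\dagger=-\zeta$.
\end{proof}

Define $\nu:E^\times\to\tilde T(\Q)$ by
\[\nu(a)=\prod_{\sigma\in\Gal(E/\Q)}\sigma(\lambda(a)).\]
Then $\nu(a)\nu(a)^\dagger=N_{E/\Q}(a)$, and each $\xi(\nu(a))$ is a product of conjugates of $a$. Let $\cO$ be the maximal order of $R[\pi]$. Choose $m_0\geq1$ with $m_0\cO\subset3p\End(\bar B)$, and a basis $e_1,\dots,e_d$ of $\cO_E$. Then
\begin{equation}\label{poly}
\nu\Bigl(1+m_0\sum t_je_j\Bigr)\in1+3p\End(\bar B)[t_1,\dots,t_d].
\end{equation}

Put $m=pm_0$. Call a prime $\ell$ \emph{good} if it splits completely in the ray class field of $E$ modulo $m$, and is large enough for all our statements about large primes to apply. By Chebotarev's theorem there are $\gg L/\log L$ good primes in $(L,2L]$ for large $L$.

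For good $\ell$, choose a generator $a_\ell\equiv1\pmod m$ of a prime of $E$ above $\ell$. By the unit theorem we can make all its conjugates $O(\ell^{1/d})$. Embed $E$ in $\Q_\ell$ by this prime, and put
\[\alpha_\ell=\nu(a_\ell),\qquad o_\ell=\lambda(\ell)\Lambda_\ell.\]
The element $\alpha_\ell$ is an isogeny of $\bar B$ of $\ell$-power degree. It lies in $\lambda(\ell)\tilde T(\Z_\ell)$, so $\alpha_\ell\Lambda_\ell=o_\ell$. At any other good prime $\ell'$ it lies in $\tilde T(\Z_{\ell'})$, so it fixes both $\Lambda_{\ell'}$ and $o_{\ell'}$. For a finite set $I$ of good primes we write $a_I$ and $\alpha_I$ for the products.

Call a lattice between $\ell\Lambda_\ell$ and $\Lambda_\ell$ \emph{Lagrangian} if its image in $B[\ell]$ is Lagrangian.

\begin{lem}\label{line}
For good $\ell$, the Galois orbit $\cP_\ell$ of $o_\ell$ consists of $\ell+1$ Lagrangian lattices and is stable under $\tilde T(\Z_\ell)$. Galois acts transitively on $\prod_{\ell\in I}\cP_\ell$ for every finite set $I$ of good primes.
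\end{lem}
\begin{proof}
The closure of $T_v$ is a split maximal torus of $\cH_\ell$. The root $\beta$ gives a homomorphism $\SL_2\to\cH_\ell$ with normal image. The image of $o_\ell$ in $B[\ell]$ is $\ker P$, which is Lagrangian because $P+P^\dagger=1$.

On the $R$-eigenspaces where $\SL_2$ acts non-trivially, $\ker P$ is the fixed space of the unipotent radical of a Borel subgroup. On each of the other eigenspaces it is zero or everything. Varying the Borel subgroup of $\SL_2$ over $\F_\ell$ gives $\ell+1$ lattices. The groups $\cH_\ell(\Z_\ell)$ and $\tilde T(\Z_\ell)$ normalise the image of $\SL_2$ and commute with $R$, so they preserve this set. The group $\SL_2(\Z_\ell)$ is perfect and transitive on it. Now apply (F4).
\end{proof}

\subsection{Congruences}

Let $\cA\subset\mathbb P^n_{\Z[1/3]}$ be the fine moduli scheme of principally polarised abelian varieties of dimension $\dim B$ with a basis of the $3$-torsion. Fix such a basis for $B$.

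Consider sublattices $\Lambda'\subset\Lambda=\prod\Lambda_\ell$ which differ from $\Lambda$ only at finitely many good primes, and on which the Weil pairing is a multiple of a perfect pairing. Each defines an isogeny $B_{\Lambda'}\to B$. Its source inherits a principal polarisation and a level structure, and so gives a point $x(\Lambda')\in\cA(\bar K)$. We have $\sigma x(\Lambda')=x(\sigma\Lambda')$ for $\sigma\in\Gal(\bar K/K)$.

Let $W=W(\bar\F_p)$, with $\ord p=1$. Call a series in $W[[t_1,\dots,t_d]]$ \emph{$p$-small} if its coefficients of degree $j$ are divisible by $p^j$, for every $j\geq0$. Such series form a ring.

\begin{lem}\label{deform}
For each $\Lambda'$ there is a vector $\Phi$ of $n+1$ $p$-small series, one of which is $1$, with the following property. If $a_I=1+m\sum t_je_j$, then $\Phi(t)$ is a vector of homogeneous coordinates of $x(\alpha_I\Lambda')$.
\end{lem}
\begin{proof}
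We use Grothendieck--Messing theory \cite{Me}. Over a nilpotent divided power thickening, lifts of an abelian scheme correspond to lifts of its Hodge filtration, and a homomorphism lifts exactly when it respects the filtrations.

Let $\cB$ be the abelian scheme over $W$ given by $B$. Let $\mathrm{Fil}\subset\mathbb D$ be its filtration in the covariant Dieudonn\'e module of $\bar B$. Let $S$ be the $p$-adic completion of $W[t_1,\dots,t_d]$. By \eqref{poly},
\[\nu\Bigl(1+m_0\sum t_je_j\Bigr)^{-1}(\mathrm{Fil}\otimes S)\subset\mathbb D\otimes S\]
is a Lagrangian direct summand, congruent to $\mathrm{Fil}\otimes S$ modulo $p$. Since $p>2$, it defines a principally polarised formal abelian scheme $\cB_t$ over $S$ which is constant modulo $p$.

Prime-to-$p$ torsion lifts uniquely, so we can form $(\cB_t)_{\Lambda'}$ with its level structure. The resulting map to $\cA$ is constant modulo $p$. It therefore has coordinates in $S$, one of which is $1$.

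When $1+m_0\sum t_je_j=a_I$, the isogeny $\alpha_I$ respects the filtrations and lifts to $\cB_t\to\cB$. It is a similitude and is the identity on $3$-torsion. So it identifies $(\cB_t)_{\Lambda'}$ with $\cB_{\alpha_I\Lambda'}$ as points of $\cA$. Finally replace $t$ by $pt$.
\end{proof}

\begin{lem}\label{schwarz}
Let $Q$ be an integer, sufficiently large in terms of $p$ and $d$. If a $p$-small series $\phi$ vanishes at $Q^{d-1/2}$ or more points of $\Z^d\cap[-Q,Q]^d$, then $\ord\phi\geq Q^{1/3}$ on $\Z^d$.
\end{lem}
\begin{proof}
Put $\kappa=1+\lceil\log_p2Q\rceil$. First take one variable, and suppose that $\ord\phi\geq j\kappa$ at $j$ distinct integers $c_1,\dots,c_j\in[-Q,Q]$. Divide to get $\phi=\chi\prod(t-c_i)+\rho$, with $\deg\rho<j$. Modulo $p^j$ the series $\phi$ is a polynomial of degree less than $j$, so $\chi\equiv0\pmod{p^j}$. Lagrange interpolation gives $\ord\rho\geq j\kappa-j\log_p2Q\geq j$ on $\Z$. Hence $\ord\phi\geq j$ on $\Z$.

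Let $\mu$ be a positive integer. We claim that if $\ord\phi\geq\mu\kappa^d$ at $d\mu\kappa^d(2Q+1)^{d-1}$ points of the box, then $\ord\phi\geq\mu$ on $\Z^d$. Call a line parallel to the last axis \emph{rich} if it contains at least $\mu\kappa^{d-1}$ of these points. The other lines contain fewer than $\mu\kappa^d(2Q+1)^{d-1}$ of them in total. So there are more than $(d-1)\mu\kappa^d(2Q+1)^{d-2}$ rich lines.

By the first paragraph, $\ord\phi\geq\mu\kappa^{d-1}$ at every integer point of a rich line. For $d=1$ this is the claim. For $d>1$, fix any integer value of $t_d$ and apply induction. The lemma follows on taking $\mu=\lceil Q^{1/3}\rceil$.
\end{proof}

\subsection{The auxiliary polynomial}

Suppose from now on that the conjecture fails for $A$. By (F1),
\begin{equation}\label{gap}
\dim H_\ell^{\der}<\dim M^{\der}\quad\text{for every }\ell.
\end{equation}
Let $L$ be a large parameter. Implied constants depend only on the choices made so far. Put $L_t=L^{3^t}$ for $t\ge0$, and define disjoint sets
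\[\cL_t=\{\text{good primes in }(L_t,2L_t]\},\qquad
\cN=\{\text{good primes in }(L^2,2L^2]\}.\]
The primes in $\cL_t$ will supply isogenies, and those in $\cN$ will supply level structure.

For $r\in\cN$, let $\Omega_r$ be the set of Lagrangian lattices at $r$ which are stable under the integers of $R$. Put $\Omega=\bigsqcup\Omega_r$, so that $|\Omega|\le L^{O(1)}$. Let $\Theta_r$ be the group of permutations of $\Omega_r$ generated by Galois and by $\tilde T(\Z_r)$, and put $\Theta=\prod\Theta_r$.

Modulo $r$, both generating groups lie in the connected group $\cH_rZ$. In it, $Z$ is a central torus of codimension $\dim H_r^{\der}$ acting trivially on $\Omega_r$. Hence
\begin{equation}\label{theta}
|\Theta_r|\ll r^{\dim H_r^{\der}}.
\end{equation}

\begin{dfn}
A \emph{configuration} $z$ consists of a finite set $I\subset\bigcup\cL_t$, called its \emph{support}, a lattice $z_\ell\in\cP_\ell$ for each $\ell\in I$, and an element $\theta\in\Theta$. For $\omega\in\Omega_r$, let $\Lambda_{z,\omega}$ equal $z_\ell$ at $\ell\in I$, equal $\theta\omega$ at $r$, and agree with $\Lambda$ elsewhere. Put
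\[\bx(z)=\bigl(x(\Lambda_{z,\omega})\bigr)_{\omega\in\Omega}\in\cA^\Omega(\bar K).\]
\end{dfn}

Galois permutes the configurations with a given support, compatibly with $\bx$. If $I'$ is disjoint from the support $I$ of $z$, then applying $\alpha_{I'}$ to all the lattices gives a configuration $\alpha_{I'}z$ with support $I\cup I'$. If $I''\subset I$ and $z_\ell=o_\ell$ for all $\ell\in I''$, then $\alpha_{I''}^{-1}z$ is a configuration with support $I\setminus I''$. Both statements follow from Lemma \ref{line} and the definition of $\Theta$.

\begin{lem}\label{variety}
For large $L$ there are an irreducible subvariety $\mathcal Y\subset\cA^\Omega_\C$ and a group $\Gamma$ of permutations of $\Omega$ such that:
\begin{enumerate}
\item[(a)] $\mathcal Y$ contains a Zariski dense set of points $\bx(z)$, with each $z$ supported at a single prime;
\item[(b)] $\Gamma$ preserves $\mathcal Y$ and acts faithfully on it;
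\item[(c)] $|\Gamma|\geq2^{|\cN|}|\Theta|$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $MZ\subset\mathrm{GSp}(V)$ and the Hodge structure $h$ of $B$ define a Shimura datum of Hodge type. For $\omega\in\Omega_r$, let $\Lambda_\omega$ be $\Lambda$ with $\omega$ in place of $\Lambda_r$. Take a level subgroup which fixes every $\Lambda_\omega$ and is trivial modulo $3$. The Shimura variety maps to $\cA^\Omega$, sending $[\tau,g]$ to the abelian varieties with Hodge structure $\tau$ and lattices $g\Lambda_\omega$.

For $\ell\in\bigcup\cL_t$, let $g_\ell$ be $\lambda(\ell)$ at $\ell$ and $1$ elsewhere. Then $[h,g_\ell]$ maps to a point $\bx(z)$ with support $\{\ell\}$. These points form an infinite set. Indeed, all homomorphisms from a fixed abelian variety to $B$ are defined over one number field, whereas the Galois orbits of the $o_\ell$ are unbounded.

So one component contains infinitely many of the points $[h,g_\ell]$. By (F6), their closure contains a weakly special subvariety of positive dimension through one of them. That point has Mumford--Tate group $M$, and $M^{\ad}$ is $\Q$-simple. Hence the subvariety is the whole component. Let $\mathcal Y$ be its image. This proves (a).

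Write the component as $\{[\tau,g_{\ell_0}]:\tau\in M(\R)^+h\}$. Put $\Lambda'_\omega=g_{\ell_0}\Lambda_\omega$, and let $F_\omega(\tau)\in\cA(\C)$ be the $\omega$-coordinate. Let $\Gamma'\subset M^{\scn}(\Q)$ consist of the elements which preserve $g_{\ell_0}\Lambda$ and are trivial modulo $3$; here $M^{\scn}$ is the simply connected cover of $M^{\der}$. Let $\Gamma$ be the group of permutations of $\Omega$ that it induces. Since $F_{\gamma\omega}(\gamma\tau)=F_\omega(\tau)$, the group $\Gamma$ preserves $\mathcal Y$.

Suppose that $F_{\gamma\omega}(h)=F_\omega(h)$. Then there is a symplectic automorphism $\delta$ of the Hodge structure $V$, trivial modulo $3$, with $\delta\Lambda'_\omega=\Lambda'_{\gamma\omega}$. It commutes with $M$, so it preserves the lattice $\bigcap_{\gamma'\in\Gamma'}\Lambda'_{\gamma'\omega}$. It is therefore an automorphism of a polarised abelian variety acting trivially on the $3$-torsion. Hence $\delta=1$ and $\gamma\omega=\omega$. This proves (b).

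By strong approximation, $\Gamma'$ surjects onto $\prod_{r\in\cN}M^{\scn}(\F_r)$. The $R$-eigenspaces of $B[r]$ are isotropic and dual in pairs. So any subspace of one of them is the component there of an $R$-stable Lagrangian. An element of $M^{\scn}(\F_r)$ fixing $\Omega_r$ pointwise is thus scalar on each eigenspace, and hence central. The centre has bounded order, so the image at $r$ has order $\gg r^{\dim M^{\der}}$. Now (c) follows from \eqref{gap} and \eqref{theta}.
\end{proof}

\begin{pro}\label{aux}
For large $L$ there is a form $f$ on $(\mathbb P^n)^\Omega$, with integer coefficients and of degree $n|\Omega|$ in each block of variables, such that:
\begin{enumerate}
\item[(a)] $\log\|f\|_1\leq L^{O(1)}$;
\item[(b)] $f$ does not vanish identically on $\mathcal Y$;
\item[(c)] $f(\bx(z))=0$ for every configuration $z$ supported in $\cL_0$.
\end{enumerate}
\end{pro}
\begin{proof}
Choose affine coordinates on each factor of $(\mathbb P^n)^\Omega$, using a standard chart that meets $\mathcal Y$, and the same chart along each $\Gamma$-orbit. They generate $\C(\mathcal Y)$, which has degree $|\Gamma|$ over the fixed field of $\Gamma$. Each coordinate has at most $|\Omega|$ conjugates. So the monomials with all exponents less than $|\Omega|$ span this extension, and $|\Gamma|$ of them are linearly independent on $\mathcal Y$. Homogenise these. Any non-zero combination of them satisfies (b).

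The number of configurations in (c) is
\[|\Theta|\prod_{\ell\in\cL_0}(\ell+2)\leq|\Theta|e^{O(L)}.\]
Since $|\cN|\gg L^2/\log L$, Lemma \ref{variety}(c) shows that this is at most $|\Gamma|/(2[K:\Q])$. The corresponding points are permuted by $\Gal(\bar K/K)$. So vanishing at them and at all their conjugates over $\Q$ imposes at most $|\Gamma|/2$ linear conditions, which cut out a subspace defined over $\Q$.

By (F5), and since $\log|\Gamma|\leq L^{O(1)}$, each condition has height at most $L^{O(1)}$. The subspace therefore has height at most $|\Gamma|L^{O(1)}$ and dimension at least $|\Gamma|/2$. By Siegel's lemma, a rational subspace of logarithmic height $\eta$ and dimension $s$ contains a non-zero integer vector with entries at most $e^{\eta/s}$ \cite[\S\S2.8--2.9]{BG}. This gives (a).
\end{proof}

\subsection{Extrapolation}

Write $\ord f(z)$ for the valuation at $v$ of $f(\bx(z))$, computed with primitive integral coordinates in each block. It is non-negative, as is its analogue at every finite place. If $f(\bx(z))\neq0$, the product formula gives
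\begin{equation}\label{liou}
\int_{\Gal(\bar K/K)}\ord f(\sigma z)\,d\sigma\ \ll\ \log\|f\|_1+n|\Omega|\sum_{\omega\in\Omega}\operatorname{ht}x(\Lambda_{z,\omega}),
\end{equation}
where $d\sigma$ is the Haar probability measure and $\operatorname{ht}$ is the logarithmic Weil height.

\begin{pro}\label{extra}
Let $L$ be sufficiently large. For every $t\geq0$, if $f$ vanishes at all configurations supported in $\cL_t$, then it vanishes at all configurations supported in $\cL_{t+1}$.
\end{pro}
\begin{proof}
Put
\[Y=L_t,\qquad b=|\cL_t|\gg Y/\log Y,\qquad\eta=\frac1{12d},\qquad s=\lfloor Y^\eta\rfloor.\]
We show that $f$ vanishes at every configuration with support $I\cup J$, where $I\subset\cL_t$, $|I|\leq b/2$ and $J\subset\cL_{t+1}$. The case $I=\emptyset$ is the proposition. We use induction on $|J|$, the case $J=\emptyset$ being the hypothesis.

Let $z$ have support $I\cup J$, fix $\ell'\in J$, and suppose that $f(\bx(z))\neq0$. By (F5) and Proposition \ref{aux}, the right side of \eqref{liou} is at most $Y^{O(1)}$, uniformly in $t$. We show that the left side is larger.

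\emph{Step 1: enough conjugates are favourable.}
Put $s'=0$ if $|I|\leq b/2-s$, and $s'=s$ otherwise. Call a conjugate $z'$ of $z$ \emph{favourable} if $z'_{\ell'}=o_{\ell'}$ and there is a set $I''\subset I$ of size $s'$ with $z'_\ell=o_\ell$ for all $\ell\in I''$.

By Lemma \ref{line}, the events $z'_\ell=o_\ell$ are independent, with probabilities $1/(\ell+1)$. If $s'=s$, then $b/4\leq|I|\leq Y$, and the probability that such an $I''$ exists is at least
\[\binom{|I|}{s}(2Y+1)^{-s}\Bigl(1-\frac1Y\Bigr)^{|I|}\geq\frac14\Bigl(\frac{b}{12sY}\Bigr)^s\geq Y^{-2\eta s}.\]
Also $\ell'\leq2Y^3$. So in both cases the favourable conjugates have measure at least $Y^{-2\eta s-4}$.

\emph{Step 2: at a favourable conjugate, $f$ is very small.}
Let $z'$ be favourable and put $y=\alpha_{I''\cup\{\ell'\}}^{-1}z'$. Apply Lemma \ref{deform} to each $\Lambda_{y,\omega}$ and substitute into $f$. We obtain a $p$-small series $\phi$ whose value at the parameter of $a_{I'}$ is $f(\bx(\alpha_{I'}y))$, computed with primitive coordinates.

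Take any $I'\subset\cL_t\setminus I$ of size $s$. The configuration $\alpha_{I'}y$ has support
\[(I\setminus I'')\cup I'\cup(J\setminus\{\ell'\}),\]
which contains at most $b/2$ primes of $\cL_t$. By induction, $f$ vanishes there. The elements $a_{I'}$ are distinct, so they give at least
\[(b/2s)^s\geq Y^{(1-2\eta)s}\]
zeros of $\phi$ in $\Z^d$. These lie in $[-Q,Q]^d$, where $Q=\lceil(CY^{1/d})^s\rceil$ for a constant $C\geq1$. For large $Y$,
\[Q^{d-1/2}\leq(2C)^{ds}Y^{(1-6\eta)s}\leq Y^{(1-2\eta)s}.\]
So Lemma \ref{schwarz} applies. Evaluating $\phi$ at the parameter of $a_{I''\cup\{\ell'\}}$ gives
\[\ord f(z')\geq Q^{1/3}\geq Y^{4\eta s}.\]

By the two steps, the left side of \eqref{liou} is at least $Y^{2\eta s-4}$. Since $s=\lfloor Y^\eta\rfloor$ and $Y\geq L$, this exceeds $Y^{O(1)}$ once $L$ is large. This contradiction completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
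If the conjecture fails, fix a large $L$ and take $f$ from Proposition \ref{aux}. By Proposition \ref{extra}, $f$ vanishes at every configuration supported in any one $\cL_t$. By Lemma \ref{variety}(a), it vanishes on $\mathcal Y$. This contradicts Proposition \ref{aux}(b).
\end{proof}

\subsection{Proof of Theorem \ref{A}}

\begin{proof}[Proof of (i)]
If $M$ is a torus, use (F1). Otherwise write $M^{\ad}=\prod M_j$ with each $M_j$ simple over $\Q$. Deligne's construction \cite[2.3.10]{De2} gives abelian varieties $A^{(j)}$ over a number field with
\[\MT(A^{(j)})^{\ad}=M_j,\qquad\MT(A\times A^{(j)})^{\ad}=M^{\ad}.\]
The conjecture for $A$ is equivalent to the conjecture for $\prod A^{(j)}$ \cite[1.6.1]{Va}.

By (F1) for $A\times A^{(j)}$, the group $H_\ell(A^{(j)})^{\ad}$ is a quotient of $H_\ell(A)$. It is non-trivial because $A^{(j)}$ is not CM. So Theorem \ref{key} applies to each $A^{(j)}$, and the conjecture is stable under products \cite{Co}.
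\end{proof}

\begin{proof}[Proof of (ii)]
By \cite{Co} we may take $A$ geometrically simple, of dimension $g\leq8$. Suppose that the conjecture fails; it then fails for every $\ell$. We use the list of irreducible minuscule subgroups of $\SL_6$ and $\SL_8$:
\begin{align*}
&\SL_6,\ \Sp_6,\ \mathrm{SO}_6,\ \SL_2\otimes\SL_3;\\
&\SL_8,\ \Sp_8,\ \mathrm{SO}_8,\ \mathrm{Spin}_7,\ \SL_2\otimes\SL_4,\ \SL_2\otimes\Sp_4,\ \SL_2^{\otimes3}.
\end{align*}
In the second row only $\Sp_8$ and $\SL_2^{\otimes3}$ are symplectic.

Suppose first that $\End(A)=\Z$. Pink \cite[5.14]{Pi} proves the conjecture unless $2g$ is a $k$-th power, or equals $\binom{2k}k$, for some odd $k>1$. This leaves $g=4$. Then $H_\ell^{\der}=\SL_2^{\otimes3}$ for all $\ell$, and (i) gives a contradiction.

Otherwise $H_1(A(\C),\C)$ has at least two irreducible constituents under $M$. They are Galois conjugate, so they have a common dimension, which is at most $8$. The simple factors of $M_\C$ act by minuscule representations, so they have types among
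\[A_1,\dots,A_7,\quad B_2,\ B_3,\quad C_3,\ C_4,\quad D_4.\]
Vasiu \cite[1.3.4, 1.3.5(iv)]{Va} proves the conjecture when each factor has type $B_k$, or $C_k$ with $k$ odd, or $A_k$ with $k+1$ prime or equal to $4$. So some factor has type $A_5$, $A_7$, $C_4$ or $D_4$.

It follows that there are exactly two constituents, each of dimension $g$, and that $M^{\ad}$ is $\Q$-simple. If $M^{\ad}$ is not absolutely simple, the constituents are not dual to each other. Each is then symplectic, and the type is $C_4$.

\emph{Type $D_4$.} The group $M^{\ad}$ is absolutely simple over $\Q$. So its Shimura datum has type $D_4^{\R}$ or non-inner type $D_4^{\mathbb H}$. In both cases $H_\ell$ surjects onto a geometric simple factor of $M^{\ad}$ \cite[7.1]{Va}, hence onto $M^{\ad}$. By (F1) this is a contradiction.

\emph{Type $C_4$.} On each constituent, $H_\ell^{\der}$ acts through $\Sp_8$ or $\SL_2^{\otimes3}$. The two images have the same rank, because the two sets of eigenvalues of $\pi$ are Galois conjugate. If both are $\Sp_8$, then Goursat's lemma and the commutant statement in (F1) give $H_\ell^{\der}=M^{\der}_{\Q_\ell}$. So both are $\SL_2^{\otimes3}$ for every $\ell\neq p$, and (i) gives a contradiction.

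\emph{Types $A_5$ and $A_7$.} Here $\End(A)\otimes\Q$ is imaginary quadratic, with signature $(a,g-a)$ and $0<a<g$. A Hodge--Tate cocharacter of $H_\ell$ has weights $0$ and $1$ on a constituent, with these multiplicities.

Suppose that the constituent is self-dual under $H_\ell^{\der}$. Then $a=g/2$, so the connected centre of $M$ consists of scalars. The two constituents are then isomorphic under $H_\ell$, contrary to (F1). By the list, $H_\ell^{\der}=\SL_2\otimes\SL_{g/2}$ for every $\ell$. Theorem \ref{key} now gives a contradiction.
\end{proof}

Theorem \ref{C} follows from Theorems \ref{A}(ii) and \ref{B}(ii).

\section{Extensions of this work}\label{ext}

By Theorem \ref{B}, further categoricity results in this setting depend only on the Mumford--Tate conjecture. For example, Theorem \ref{A}(i) gives categoricity whenever all simple factors of $\bG_\C$ have type $A_1$. This includes Hilbert modular varieties of every dimension. In that case the arithmetic input also follows from \cite{Va}.

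The proof of Theorem \ref{key} needs a factor of type $A_1$ in Step 1 of Proposition \ref{extra}. There the Galois orbit of a neighbouring lattice is a projective line, so a given neighbour has probability about $1/\ell$. For a factor of higher rank the orbit has at least about $\ell^2$ elements. The resulting loss of $Y^{-s}$ outweighs the gain in Step 2. In particular, the argument does not exclude $H_\ell^{\der}=\SL_3\otimes\SL_3$ for an abelian ninefold with imaginary quadratic multiplication of signature $(3,6)$. So the categoricity of $\cA_9$ is left open here.

\end{document}
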